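\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,esint}
\usepackage[margin=2.2cm]{geometry}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate,1]{label=(\alph*),leftmargin=*}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{lema}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\sm}{\mathrm{sm}}
\renewcommand{\Re}{\operatorname{Re}}
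\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}
\title[Fibrations by special Lagrangian tori]{Fibrations by special Lagrangian tori\\ for maximal Calabi--Yau degenerations:\\ the sharp volume exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Ricci-flat fibers $X_z$ of a maximal Calabi--Yau degeneration are fibered by special Lagrangian tori outside a set of relative volume at most $|\log|z||^{-2+\epsilon}$, for every $\epsilon>0$. The exponent is the same in all dimensions, and the K\"ahler class need not be rational. Near our tori the metric is almost flat, and for fibrations with this property the bound fails with $\epsilon=0$. The proof is Riemannian. Its main tool is a monotonicity formula for the entropy of the heat kernel, in which minimality of the tori replaces the dimension of $X_z$ by that of the base.
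\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

According to Strominger, Yau and Zaslow \cite{SYZ}, a Calabi--Yau manifold close to a large complex structure limit should be fibered by special Lagrangian tori. Kontsevich and Soibelman \cite{KS} and Gross and Wilson \cite{GW} made this more precise: the Ricci-flat metric should be almost flat near the tori, except over a part of the base of codimension two. In this article we prove the volume estimate suggested by this picture. We begin with the setting.
\smallskip

Let $f^\circ\colon X^\circ\to\D^*$ be a \emph{maximal Calabi--Yau degeneration}: a projective family of Calabi--Yau $n$-folds $X_z$, meromorphic at the origin, whose monodromy on $H^n$ has a Jordan block of size $n+1$. Let $f\colon X\to \D$ be a semistable model, let $\omega_X$ be a K\"ahler form on $X$, and put
\[
t=-1/\log|z|.
\]
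The fiber $X_z$ carries a holomorphic volume form $\Omega_z$ and a Ricci-flat metric in the class of $\omega_X|_{X_z}$. We rescale this metric to have diameter one, call the result $g_z$, and write $\mu_z$ for its volume measure normalized to mass one. A maximal face of the essential skeleton gives a point of $X$ near which $f=z_0\cdots z_n$, and a \emph{vanishing torus} $T_z=\{|z_0|=\dots=|z_n|\}\subseteq X_z$. The expected tori have size about $t$. The $t$-neighborhood of a set of codimension two has measure about $t^2$, so this is the expected measure of the region where they are not seen.
\smallskip

Fern\'andez de Bobadilla and Pe{\l}ka \cite[Theorems 1.1 and 1.2]{FP} obtained an asymptotic form of this picture for any $\omega_X$. They constructed auxiliary K\"ahler forms in the class of $\omega_X|_{X_z}$, and Lagrangian torus fibrations over an expanded version of the skeleton with its faces of codimension two removed. On a region of measure $1-o(1)$, their forms are asymptotically Ricci-flat and their tori are asymptotically special.

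For the Ricci-flat metric itself, Li constructed special Lagrangian fibrations on regions of measure $1-o(1)$ in the Fermat family \cite{Li1}. He reduced the case of an arbitrary polarized maximal degeneration to the existence of valuatively independent bases of sections \cite{Li2,Li3}, and Blum and Liu \cite{BL} constructed such bases. This proves the \emph{metric SYZ conjecture} \cite[Conjecture 1.1]{Li3}. That argument passes through a non-archimedean limit and does not give a rate. Our main result is the following.

\begin{theo}\label{theo:main}
Let $f\colon X\to\D$ be a semistable model of a maximal Calabi--Yau degeneration, or the model used in \cite[Theorem 1.1]{FP}. Let $\omega_X$ be any K\"ahler form on $X$, and fix $\epsilon>0$. For all sufficiently small $z\neq0$ there are an open set $X_z^{\sm}\subseteq X_z$ and a smooth locally trivial fibration $\ell_z$ of $X_z^{\sm}$ over an $n$-manifold, with the following properties.
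\begin{enumerate}
\item\label{it:slag} \emph{Special Lagrangian fibration.} The fibers of $\ell_z$ are special Lagrangian tori for $(g_z,\Omega_z)$. All of them are homologous to $T_z$ and have the same phase.
\item\label{it:volume} \emph{Volume filling.} We have
\[
\mu_z(X_z\setminus X_z^{\sm})\leq t^{2-\epsilon}.
\]
\item\label{it:flat} \emph{Flatness near the fibers.} There is a radius $R=R(z)\leq t^{1-\epsilon}$, with $R\to0$ and $R/t\to\infty$, such that every fiber is the central torus of a neighborhood $\T\times B^n(1)$. Here $\T$ is a flat torus of diameter $o(1)$, and $R^{-2}g_z$ differs from the product metric by $o(1)$ in $C^2$, uniformly over all fibers.
\end{enumerate}
\end{theo}

After a finite base change, a multiple of any polarization is the restriction of a K\"ahler class on a semistable model. Hence Theorem \ref{theo:main} applies to all polarized maximal degenerations. The proof does not use \cite{Li2,Li3,BL}. It does not use projectivity either, see Section \ref{sec:setting}. The next result shows that the exponent cannot be improved, and that the loss $\epsilon$ cannot be removed.

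\begin{prop}\label{prop:sharp}
Let $n\geq2$ and $X_z=S_z\times E_z^{n-2}$, where $S_z$ and $E_z$ are polarized maximal degenerations of K3 surfaces and of elliptic curves, and take the product polarization. If fibered open sets $X_z^{\sm}\subseteq X_z$ satisfy Theorem \ref{theo:main}\ref{it:slag},\ref{it:flat}, then $t^{-2}\mu_z(X_z\setminus X_z^{\sm})\to\infty$.
\end{prop}

This sharpness depends on condition \ref{it:flat}. The full SYZ conjecture asks to continue the fibration, with singular fibers, over the rest of $X_z$, as can be done for K3 surfaces \cite{GW}. We do not prove that. Nor do we claim that the base of $\ell_z$ is connected, or compare it with the skeleton.
\smallskip

We now describe the proof. Let $G\subseteq X_z$ be the union of all tori as in \ref{it:slag} and \ref{it:flat}, see Definition \ref{def:chart}. By Chern--Weil theory the mean of $t^4|\Rm|^2$ is $O(t^2)$. So outside a set $Z$ of measure about $t^2$, the curvature is small at the scale of the tori, in an integral sense. Such bounds were applied to collapsing Einstein $4$-manifolds by Cheeger and Tian \cite{CT}. Small integral curvature alone does not produce tori: we must also control their shape, and avoid points near which $X_z$ resembles an orbifold.

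In Section \ref{sec:local} we give local criteria for a point to lie in $G$, and deduce that $G$ has measure bounded from below. Then we fix $p\notin Z$ and show, by induction from large balls to small ones, that $G$ fills most of every ball around $p$, down to a radius slightly larger than $t$. The inductive step has two parts. In Section \ref{sec:heat} we show that if $G$ fills most of the larger balls, then the entropy of the heat kernel at $p$ is almost monotone with the constant of dimension $n$. This keeps the tori from becoming thin. In Section \ref{sec:spread} we move the tori along geodesics, by a theorem of Colding and Naber, and regain the density lost in passing to a smaller ball. Section \ref{sec:volume} bounds the set of points which lie in neither $Z$ nor $G$ by a covering argument. Proposition \ref{prop:sharp} is proved in Section \ref{sec:sharp}.

\section{Preliminaries on the Ricci-flat metric}

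\subsection{Setting and conventions}\label{sec:setting}

We use only the following properties of the model, for which see \cite[Proposition 2.1 and Lemma 7.1]{FP} and \cite{BJ}. The map $f\colon X\to\D$ is proper and holomorphic, $(X,\omega_X)$ is K\"ahler, the central fiber is snc, and the other fibers are smooth and connected. They carry nowhere vanishing holomorphic $n$-forms with $\int_{X_z}|\Omega_z\wedge\bar\Omega_z|\asymp t^{-n}$. In a polydisc around some point $o\in X$ we have $f=z_0\cdots z_n$, and $\Omega_z$ is a fixed holomorphic unit times $d\log z_1\wedge\dots\wedge d\log z_n$. The case $n=1$ is trivial, so let $n\geq2$.

We write $M=X_z$, $T=T_z$, $\mu=\mu_z$, and denote the complex structure by $J$. Constants $C,c>0$, including those implicit in $\asymp$, depend only on the data above and on displayed parameters. The number $t$ is always small in terms of all parameters fixed so far. The symbol $o(1)$ refers to $t\to0$ and is uniform in all points and radii, and $\Psi(\delta)$ denotes a quantity which tends to $0$ with $\delta$. The \emph{density} of a set $E$ in a ball $B$ is $\mu(E\cap B)/\mu(B)$. We put
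\[
\Theta(p,r)=\frac{\vol B(p,r)}{t^nr^n},\qquad \cM\varphi(p)=\sup_{r>0}\fint_{B(p,r)}|\varphi|.
\]

\subsection{Tools from Riemannian geometry}

The following facts hold on a closed Ricci-flat manifold of dimension $2n$, with constants depending only on $n$ and on displayed parameters. None requires a lower volume bound. We use freely the Bishop--Gromov inequality and its consequences: doubling, the weak $(1,1)$ inequality for $\cM$, and the bound $\vol B(p,\lambda r)\leq C\lambda\vol B(p,r)$ for $\lambda\leq 1$, $r\leq\diam M$. We also use the Poincar\'e and mean value inequalities, the cutoff functions with bounded gradient and Laplacian, and the segment inequality
\[
\fint_{B(p,r)}\fint_{B(p,r)}\int_0^1\varphi(\gamma_{xy}(v))\,dv\,dx\,dy\leq C\fint_{B(p,2r)}\varphi\qquad(\varphi\geq0),
\]
where $\gamma_{xy}\colon[0,1]\to M$ is a minimizing geodesic from $x$ to $y$. See \cite{CC1,Ch}.

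Let $k_\tau$ be the heat kernel and $P_\tau=e^{\tau\Delta}$. For a fixed point $p$ put $u=-\log k_\tau(p,\cdot)$, $d\nu=e^{-u}d\vol$ and $d_p=d(p,\cdot)$. The estimates of Li--Yau \cite{LY} and Hamilton \cite{Ham} give, for every $\zeta\in(0,1)$,
\begin{equation}\label{eq:LY}
\Big|u-\log\vol B(p,\sqrt\tau)-\frac{d_p^2}{4\tau}\Big|\leq\zeta\frac{d_p^2}{\tau}+C_\zeta,
\qquad |\nabla u|\leq \frac{C}{\sqrt\tau}\Big(1+\frac{d_p}{\sqrt\tau}\Big).
\end{equation}
The entropy $\cS(\tau)=\int u\,d\nu$ and the function $I(\tau)=\int|\nabla u|^2d\nu=\int\Delta u\,d\nu$ satisfy
\begin{equation}\label{eq:entropy}
\cS=\log\vol B(p,\sqrt\tau)+O(1),\qquad \cS'=I\in[0,n/\tau],\qquad I'=-2\int|\nabla^2u|^2d\nu,
\end{equation}
see \cite{LY,Ni}. In particular, by the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:dyadic}
\int_{\tau_0}^{3\tau_0}\Big(\int|\nabla^2u|^2d\nu\Big)^{1/2}d\tau\leq C\qquad\text{for every }\tau_0>0.
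\end{equation}

A \emph{$\delta$-splitting map on $B(q,\sigma)$} is a harmonic map $h\colon B(q,2\sigma)\to\R^k$ such that, for all $i,j$, the mean of $|\langle\nabla h_i,\nabla h_j\rangle-\delta_{ij}|$ is at most $\delta^2$. By the Bochner formula, on $B(q,\sigma)$ it satisfies $|\nabla h|\leq C$ and $\sigma^2\fint|\nabla^2h|^2\leq C\delta^2$. A point $q$ is \emph{$(\delta,\sigma)$-Euclidean of dimension $k$} if $B(q,\sigma/\delta)$ is within Gromov--Hausdorff distance $\delta\sigma$ of the ball $B^k(\sigma/\delta)\subseteq\R^k$.

\begin{enumerate}[label=(R\arabic*)]
\item\label{R:split} \cite{CC1,CC2} If $q$ is $(\delta,\sigma)$-Euclidean of dimension $k$, then $B(q,\sigma)$ has a $\Psi(\delta)$-splitting map $h$ to $\R^k$, with $h(q)=0$, which is a $\Psi(\delta)\sigma$-Gromov--Hausdorff approximation. Moreover, $\vol B(q,\lambda\sigma)/\vol B(q,\sigma)$ is within $\Psi(\delta)$ of $\lambda^k$ for each fixed $\lambda\in(0,1)$.
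\item\label{R:reg} \cite{CC1,Col,And} There is $\delta_n>0$ such that if $B(q,\sigma)$ has a $\delta_n$-splitting map to $\R^{2n}$, then $|\Rm|(q)\leq C\sigma^{-2}$.
\item\label{R:ae} \cite[Theorem 2.1]{CC2} At almost every point of a pointed measured Gromov--Hausdorff limit of such manifolds, all tangent cones are Euclidean.
\item\label{R:CN} \cite[Theorem 1.1 and Corollary 3.7]{CN} Let $\gamma\colon[0,1]\to M$ be a minimizing geodesic of length $l$, let $v,v'\in[\vartheta,1-\vartheta]$ and $r\leq c_\vartheta l$. Then the balls $B(\gamma(v),r)$ and $B(\gamma(v'),r)$ are within Gromov--Hausdorff distance $C_\vartheta|v-v'|^{\alpha}r$, where $\alpha=\alpha(n)>0$, and the ratio of their volumes is at most $C_\vartheta$.
\end{enumerate}

\subsection{Global estimates}

For the moment let $(g,\omega)$ be the Ricci-flat metric in the class $t[\omega_X|_M]$, so $\vol M\asymp t^n$. Let $U\subseteq M$ be the part of $M$ in a small polydisc around $o$. On $U$ put
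\[
w_j=-t\log|z_j|,\qquad w=(w_1,\dots,w_n),\qquad g_0=t^2\sum\nolimits_{j=1}^n|d\log z_j|^2,
\]
and let $U'=\{w_0,\dots,w_n\geq\frac1{2n+2}\}$. The metric $g_0$ is flat. Since $d\vol_g$ is proportional to $|\Omega_z\wedge\bar\Omega_z|$, we have $d\vol_g\asymp d\vol_{g_0}$ on $U$, and $\mu(U')\geq c$. Let $\Omega$ be the constant multiple of $\Omega_z$ such that $\Re\Omega$ has comass one and $\int_T\Omega>0$. Then
\begin{equation}\label{eq:period}
\int_T\Omega\asymp t^n,\qquad |dw_1\wedge\dots\wedge dw_n\wedge\Omega|\asymp1\quad\text{on }U.
\end{equation}
After shrinking $\D$, choose finitely many integral classes spanning $H^2(X,\R)$. Let $\beta_j$ be the $g$-harmonic representatives of their restrictions to $M$, and put
\[
\cE=t^4\Big(|\Rm|^2+\sum\nolimits_j|\beta_j|^2\Big).
\]

The diameter bound in the next lemma is due to Li and Tosatti \cite{LT} in the polarized case. The comparison form $\omega'$ in its proof is a variant of those in \cite{LT} and \cite[\S4.2]{FP}.

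\begin{lema}\label{lem:global}
The following hold.
\begin{enumerate}
\item\label{it:w} The map $w$ extends smoothly to $M$, with $|w|\leq C$ and $\int(|\nabla w|^2+|\Delta w|+t\operatorname{tr}_\omega\omega_X)\,d\mu\leq C$.
\item\label{it:W0} There is $W_0\subseteq U'$ with $\mu(W_0)\geq c$ such that $\Theta(q,r)\geq c$ for $q\in W_0$ and $t\leq r\leq1$. Moreover, $\diam M\asymp1$.
\item\label{it:E} We have $\int\cE\,d\mu\leq Ct^2$.
\end{enumerate}
\end{lema}
\begin{proof}
\ref{it:w} Extend $|z_j|$ to $X$ as the norm of the defining section of the corresponding component of the central fiber, for a smooth hermitian metric. On $M$ this norm lies between $c|z|$ and $C$. Hence $|w_j|\leq C$ and $\pm i\partial\bar\partial w_j\leq Ct\omega_X$. For a small constant $c$ we get
\[
\omega':=t\omega_X+c\,i\partial\bar\partial|w|^2\geq\tfrac12t\omega_X+2c\sum\nolimits_j i\partial w_j\wedge\bar\partial w_j .
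\]
The claim follows because $\int\omega'\wedge\omega^{n-1}=\int\omega^n$.

\ref{it:W0} Similarly, $\int\omega\wedge(\omega')^{n-1}=\int\omega^n$ shows that $\operatorname{tr}_{g_0}g$ has bounded mean on $(U,g_0)$. So on a subset $W_0\subseteq U'$ of measure at least $c$, its means over all centered $g_0$-balls of radius at most $c$ are bounded by $C$. Let $q\in W_0$. The $g_0$-gradient of $d_q$ has length at most $(\operatorname{tr}_{g_0}g)^{1/2}$. Summing the Poincar\'e inequality for $g_0$ over dyadic balls, we see that $d_q$ has mean at most $Cr$ on $B_{g_0}(q,r)$ for $r\leq c$. Thus half of this ball lies in $B(q,2Cr)$, and doubling gives $\Theta(q,r)\geq c$. In particular $\mu(B(q,1))\geq c$, so $\diam M\leq C$. The variance of $w_1$ is at least $c$, so \ref{it:w} and the Poincar\'e inequality give $\diam M\geq c$.

\ref{it:E} The integral of $|\Rm|^2$ is a dimensional multiple of $c_2(M)\cdot[\omega]^{n-2}=O(t^{n-2})$. By the Hodge--Riemann relations, the $L^2$ norm of the harmonic representative of a class depends on the K\"ahler metric only through its K\"ahler class. We compute it for $t\omega_X|_M$ and compare with the restriction of a fixed closed form on $X$. This gives $\int|\beta_j|^2d\vol\leq Ct^{n-2}$.
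\end{proof}

From now on we rescale $g$ by a bounded factor so that $\diam M=1$, that is, $g=g_z$. We rescale $\omega$ and $\Omega$ accordingly. All the estimates above persist, and $\Theta(p,1)\asymp1$ for every $p$.

\subsection{The volume of balls of radius \texorpdfstring{$t$}{t}}

Fix a smooth function $\psi\colon\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and put
\[
F(q)=\log\int_M\psi(d_q/t)\,d\vol .
\]
Then $F(q)=\log\vol B(q,t)+O(1)$ and $|\nabla F|\leq C/t$. This function will measure how thin the tori are. For $\varphi\geq0$ put $\cA\varphi(q)=\fint_{B(q,2t)}\big(\varphi(y)+\int_0^1\varphi(\gamma_{qy}(v))\,dv\big)dy$. By the segment inequality,
\begin{equation}\label{eq:A}
\int_{B(x,t)}\cA\varphi\leq C\int_{B(x,6t)}\varphi .
\end{equation}
The following is a commutator estimate in the spirit of \cite{DL}. Related estimates for flows on manifolds appear in \cite{CN,KW}.

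\begin{lema}\label{lem:commutator}
For a vector field $Y$ defined near $\bar B(q,2t)$ we have $|\langle\nabla F,Y\rangle|(q)\leq C\cA|\nabla Y|(q)$.
\end{lema}
\begin{proof}
Differentiate $e^F$ under the integral sign and add $0=\int\operatorname{div}(\psi(d_q/t)Y)$. With $d=d(q,y)$ we get
\[
\langle\nabla e^F,Y\rangle(q)=\int\Big(t^{-1}\psi'(d/t)\big(\langle\nabla_qd,Y(q)\rangle+\langle\nabla_yd,Y(y)\rangle\big)+\psi(d/t)\operatorname{div}Y(y)\Big)dy .
\]
By the first variation formula, the inner bracket is at most $2t\int_0^1|\nabla Y|(\gamma_{qy}(v))\,dv$ in absolute value.
\end{proof}

\section{Special Lagrangian tori at small scales}\label{sec:local}

We use integers $N_1\ll N_2\ll N$ which depend only on $n$ and are chosen in this order: $N_1$ in Lemma \ref{lem:torus}, and the other two in Lemma \ref{lem:regular}. Then we fix an arbitrary $a>0$, sufficiently small in terms of these integers, and put
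\[
\Lambda=\log(1/t),\qquad K=t^{-a},\qquad R=K^{n+1}t,\qquad s=K^{N_1}t .
\]
The constants $C,c$ do not depend on $a$.

\subsection{Charts and the fibered region}

\begin{definition}\label{def:chart}
A \emph{chart} is an open embedding $\Phi\colon\T\times B^n(3R)\to M$, where $\T$ is a flat $n$-torus of diameter at most $R/K$, with the following two properties. First, $R^j|\partial^j(\Phi^*g-g_{\rm flat})|\leq1/K$ for $j=0,1,2$, in flat coordinates $(\theta,x)$. Second, each torus $\Phi(\T\times\{x\})$ is calibrated by $\Re\Omega$ and homologous to $T$.

We denote by $G$ and $G^+$ the unions, over all charts, of $\Phi(\T\times B^n(R))$ and of $\Phi(\T\times B^n(2R))$.
\end{definition}

The tori have volume $\int_T\Omega$, so $\Theta(q,R)\asymp1$ for $q\in G$.

\begin{lema}\label{lem:glue}
Two tori lying over $B^n(2R)$ in two charts are disjoint or equal. Hence the tori in $G$ are the fibers of a smooth locally trivial fibration, which satisfies Theorem \ref{theo:main}\ref{it:slag},\ref{it:flat} if $(n+1)a\leq\epsilon$.
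\end{lema}
\begin{proof}
Suppose that a torus $L$ of the second chart meets $\Phi(\T\times B^n(2R))$. It has diameter $O(R/K)$, so it lies in the image of $\Phi$. Its second fundamental form is $O(1/(KR))$, hence so is the Hessian of each function $x_j|_L$. This function has a critical point, so its gradient is $o(1)$. Thus $L$ is the graph of a map $x(\theta)$, with $\nabla x=o(1)$, on a finite cover of $\T$.

The forms $\omega$ and $\Omega$ are parallel, so their coefficients in the chart are constant up to $o(1)$. After orthogonal changes of coordinates, they are within $o(1)$ of $\sum d\theta_j\wedge dx_j$ and $\bigwedge(d\theta_j+i\,dx_j)$. Moreover, $\omega$ and $\Im\Omega$ vanish exactly on all tori $\T\times\{x\}$. So for $\xi=\sum x_j(\theta)\,d\theta_j$, the equations $\omega|_L=\Im\Omega|_L=0$ give $|d\xi|+|d^*\xi|\leq o(1)|\nabla\xi|$. On a flat torus $\|\nabla\xi\|_2^2=\|d\xi\|_2^2+\|d^*\xi\|_2^2$. Hence $x(\theta)$ is constant.

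The charts therefore define a foliation of $G$ by compact leaves, each with a saturated product neighborhood. Its leaf space is a Hausdorff manifold, and the quotient map is the required fibration.
\end{proof}

It remains to estimate $\mu(M\setminus G)$.

\subsection{Regularity of calm balls}

\begin{definition}
A ball $B(q,\sigma)$ with $s\leq\sigma\leq K^4s$ is \emph{calm} if $\fint_{B(q,2\sigma)}\cE\leq K^{-N}$, and $\vol B(y,t)\geq t^{2n}/K$ for some $y\in B(q,\sigma/10)$. A point $q$ is \emph{calm} if $\cM\cE(q)\leq K^{-N}$ and $\vol B(q,t)\geq t^{2n}/K$. In that case all the balls $B(q,\sigma)$ with $s\leq\sigma\leq K^4s$ are calm.
\end{definition}

For a splitting map $h$ on $B(q,\sigma)$, let $Q$ be the Gram matrix of $\nabla h_1,\dots,\nabla h_k,J\nabla h_1,\dots,J\nabla h_k$, and let $\bar Q$ be its mean on $B(q,\sigma)$. If $k=n$, then
\begin{equation}\label{eq:det}
\det Q=|\Omega(\nabla h_1,\dots,\nabla h_n)|^4=|dh_1\wedge\dots\wedge dh_n\wedge\Omega|^4 .
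\end{equation}

\begin{lema}\label{lem:regular}
Let $h$ be a $\delta$-splitting map to $\R^k$ on a calm ball $B(q,\sigma)$.
\begin{enumerate}
\item\label{it:gram} For $y\in B(q,\sigma/2)$ and $K^{-N_2}\sigma\leq r\leq\sigma/10$ we have $\fint_{B(y,r)}|Q-\bar Q|\leq C\delta$.
\item\label{it:smooth} Assume that $k=n$, $\det\bar Q\geq1/A$ and $\delta\leq\delta(A)$. Then on $B(q,\sigma/3)$ we have
\[
|\nabla^j\Rm|\leq C_j\sigma^{-2-j},\qquad|\nabla^{2+j}h|\leq C_j\delta\sigma^{-1-j}\qquad(j\geq0),
\]
and there is an almost orthonormal frame $e_1,\dots,e_{2n}$ with $|\nabla e_i|\leq1/\sigma$. On this ball, $F$ has oscillation at most $C$, and the injectivity radius is at least $ct^{1-2n}e^F\geq c't/K$.
\end{enumerate}
\end{lema}
\begin{proof}
Rescale so that $\sigma=1$, and put $r_0=K^{-N_2}$. We choose $N$ so large that
\begin{equation}\label{eq:tiny}
\Big(\fint_{B(q,2)}|\Rm|^2\Big)^{1/2}\leq K^{2N_1+8-N/2}\leq r_0^{2n}.
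\end{equation}

\ref{it:gram} On a Ricci-flat manifold the Hessian of a harmonic function satisfies $\Delta\nabla^2h=\Rm*\nabla^2h$. So $\varphi=|\nabla^2h|$ satisfies $\Delta\varphi\geq-C|\Rm|\varphi$ weakly. Let $\chi$ be a cutoff function supported in $B(q,1)$ and equal to $1$ on $B(q,3/4)$. Write $k_\tau=k_\tau(y,\cdot)$, where $r_0^2\leq\tau\leq1$. By \eqref{eq:LY} we have $k_\tau\leq Cr_0^{-2n}/\vol B(q,1)$ everywhere, and $k_\tau+|\nabla k_\tau|\leq C/\vol B(q,1)$ on the support of $\nabla\chi$. Hence
\[
\frac{d}{d\tau}\int\chi\varphi k_\tau\geq-Cr_0^{-2n}\fint_{B(q,1)}|\Rm|\varphi-C\fint_{B(q,1)}\varphi\geq-C\delta,
\]
by \eqref{eq:tiny}. Integrating from $r^2$ to $1$ gives $\fint_{B(y,r)}\varphi\leq C\delta$. Since $|\nabla Q|\leq C\varphi$, the claim follows by summing the $L^1$ Poincar\'e inequality over dyadic balls.

\ref{it:smooth} Let $e_1,\dots,e_{2n}$ be constant linear combinations of the $\nabla h_i$ and $J\nabla h_i$ whose mean Gram matrix on $B(q,1)$ is the identity. They satisfy $\operatorname{div}e_i=0$ and $\Delta|e_i|^2=2|\nabla e_i|^2$. Fix $y\in B(q,1/2)$ and let $r_0\leq r\leq1/100$. By \ref{it:gram}, their Gram matrix is within $C_A\delta$ of the identity in the mean on $B(y,4r)$. So on $B(y,2r)$ we have $|e_i|\leq C$ and $r^2\fint|\nabla e_i|^2\leq C_A\delta$.

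Consider the heat kernel based at $y$. By \eqref{eq:entropy},
\[
\tau\int\Big|\nabla^2u-\frac g{2\tau}\Big|^2d\nu=-\frac12\frac d{d\tau}\big(\tau I+\cS-n\log\tau\big).
\]
Calmness gives $\vol B(q,1)\geq K^{-1-2n(N_1+4)}$, and $\vol B(y,r_0)\leq Cr_0^{2n}$. So the integral of the above expression over $[r_0^2,10^{-4}]$ is at most $CN_1\log K$. Hence for some $\tau=r^2$ in this interval, the function $b=2\tau u$ satisfies
\[
\fint_{B(y,2r)}|\nabla^2b-g|^2\leq CN_1/N_2,\qquad|\nabla b|\leq Cr\quad\text{on }B(y,2r).
\]
The functions $\varphi_i=\langle\nabla b,e_i\rangle$ then satisfy $\fint_{B(y,2r)}|\nabla\varphi_i-e_i|^2\leq CN_1/N_2+C_A\delta$. Since $\operatorname{div}e_i=0$, this integral does not increase when $\varphi_i$ is replaced by the harmonic function with the same boundary values. For $N_2/N_1$ large and $\delta\leq\delta(A)$ we obtain a $\delta_n$-splitting map to $\R^{2n}$ on $B(y,r)$.

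By \ref{R:reg} we get $|\Rm|\leq Cr_0^{-2}$ on $B(q,1/2)$. Thus $\Delta|\Rm|\geq-Cr_0^{-2}|\Rm|$ there. The mean value inequality on balls of radius $r_0$, together with \eqref{eq:tiny}, improves the bound to $|\Rm|\leq Cr_0^{n}\leq1$ on $B(q,0.45)$. Elliptic estimates in exponential coordinates now give the bounds on the derivatives of $\Rm$ and $h$ on $B(q,0.4)$. In particular $(e_i)$ is an almost orthonormal frame there, with $|\nabla e_i|\leq C_A\delta\leq1$. Lemma \ref{lem:commutator}, applied to each $e_i$, gives $|\nabla F|\leq C$ on $B(q,1/3)$. The bound on the injectivity radius follows from the bounds on curvature and volume, by \cite[\S4]{CGT}.
\end{proof}

\subsection{Construction of the tori}

The last step of the next proof is the deformation theory of McLean \cite{McL}, which Zhang \cite{Zh} applied to collapsed regions of bounded curvature. Here we need to keep track of its dependence on the shape of the torus.

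\begin{lema}\label{lem:torus}
In the situation of Lemma \ref{lem:regular}\ref{it:smooth}, assume that some fiber of $h$ has a compact component $L_0\subseteq B(q,\sigma/8)$ of class $\pm[T]$ and volume at most $At^n$. Then $B(q,\sigma/8)\subseteq G$, and each component of a fiber which meets this ball has class $\pm[T]$ and volume at most $CAt^n$.
\end{lema}
\begin{proof}
On $B(q,\sigma/3)$ the map $h$ is a submersion whose fibers have second fundamental form at most $1/\sigma$. So $L_0$ has injectivity radius at least $ct/K$, and the volume bound gives $\diam L_0\leq CAK^{n-1}t$. Join $L_0$ to a given point $y\in B(q,\sigma/8)$ by a path in this ball of length at most $\sigma/4$, and transport $L_0$ horizontally over the image of the path. The transport is $2$-bi-Lipschitz, by the bound on $\nabla^2h$. The transported component contains the moving point of the path, so it stays in $B(q,\sigma/3)$. We conclude that the component $L$ through $y$ has the stated class and volume, and $\diam L\leq CAK^{n-1}t$.

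Now rescale so that $t=1$. Call a quantity \emph{negligible} if it is at most $K^{C(n)-N_1}$, together with its first ten derivatives. We choose $N_1$ larger than all the exponents which occur below.

\emph{Step 1: $L$ is close to a flat torus.} The curvature and the second fundamental form of $L$ are negligible. Because of the frame $(e_i)$, the holonomy of $TM$, hence of $TL$, along loops of length at most $K^n$ differs negligibly from the identity. The group $\pi_1(L)$ is generated by geodesic loops of length at most $2\diam L$. By the commutator estimate \cite[\S2.4]{BK}, the commutator of two of them is represented by a loop of negligible length. This is less than the injectivity radius, so $\pi_1(L)$ is abelian. By Gromov's theorem \cite{Gr}, the almost flat manifold $L$ is finitely covered by a nilmanifold, so it is aspherical. Thus $\pi_1(L)\cong\Z^n$.

By the Bochner formula, a harmonic $1$-form $\alpha$ on $L$ satisfies $\|\nabla\alpha\|_2\leq CK^{-N_1}\|\alpha\|_2$. By elliptic estimates, $\nabla\alpha$ is negligible if $\fint|\alpha|^2=1$. So the Albanese map $L\to\T$, defined by an orthonormal basis of such forms, is a covering which is isometric up to a negligible error. It induces an isomorphism on $\pi_1$, hence it is a diffeomorphism. Note that $\diam\T\leq K^n=R/K$.

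\emph{Step 2: $L$ is almost special Lagrangian.} Since $\Delta|\beta_j|\geq-C|\Rm||\beta_j|$, calmness and the mean value inequality give $|\beta_j|\leq CK^{-N/2}$ on $L$. The space $H_2(L,\R)$ is spanned by $2$-tori of area at most $CK^{2n}$. The periods of $\beta_j$ on these tori are integers of absolute value less than one, so they vanish. The class $[\omega]$ is a real combination of the $[\beta_j]$, so $\omega|_L$ is exact. Its coefficients in the flat coordinates $\theta$ of $\T$ thus have mean zero. They have negligible derivatives, so they are negligible. It follows that $\Omega|_L$ is, up to a negligible error, a constant of modulus one times the volume form. Orient $L$ so that $[L]=[T]$. Then $\int_L\Omega>0$, so the constant can be taken to be $1$.

\emph{Step 3: perturbation.} Trivialize $h$ near $L$ by horizontal transport along rays. Choose linear coordinates $x$ on the base so that, at $y$, the vector $\partial/\partial x_j$ is the normal part of $J\partial/\partial\theta_j$. On $\T\times B^n(4R)$, the tensors $g$, $\omega$, $\Omega$ then differ negligibly from
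\[
\sum(d\theta_j^2+dx_j^2),\qquad\sum d\theta_j\wedge dx_j,\qquad\bigwedge(d\theta_j+i\,dx_j).
\]
For $|x|\leq3R$ we look for a map $\xi\colon\T\to\R^n$ of mean zero such that $\omega$ and $\Im\Omega$ vanish on the graph of $x+\xi$. On any graph both forms are exact, by Step 2. View $\xi$ as a $1$-form. Up to signs, the equation reads $(d\xi,d{*}\xi)=\mathcal R_x(\xi)$, where $\mathcal R_x$ is the sum of a fixed polynomial in $\nabla\xi$ without terms of degree less than two, and of a first order operator with negligible coefficients. The operator $(d,d*)$ maps $1$-forms of mean zero isomorphically onto pairs of exact forms. Since $\diam\T\leq K^n$, its inverse has norm at most $K^{C(n)}$ from $C^{4,1/2}$ to $C^{5,1/2}$. For $N_1$ large, the contraction principle gives a smooth family of solutions $\xi_x$, of size at most $K^{C(n)-N_1}$ in $C^3$ jointly in $(\theta,x)$. Then $\Phi(\theta,x)=(\theta,x+\xi_x(\theta))$ is a chart, and $y\in\Phi(\T\times B^n(R))$.
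\end{proof}

\subsection{Criteria for a point to be fibered}

Let $q$ be $(\delta,\sigma)$-Euclidean of dimension $n$, with $\delta$ small. The map $h|_{B(q,\sigma)}$ from \ref{R:split} is proper over $B^n(\sigma/2)$. Its regular fibers over this ball define a class in $H_n(M,\Z)$, up to sign, which we call the \emph{fiber class} of $(q,\sigma)$. Two such maps, for equal or nearby centers, differ by at most $\Psi(\delta)\sigma$ after an orthogonal transformation. The linear homotopy between them shows that the fiber class is well defined and locally constant in $q$.

\begin{lema}\label{lem:criteria}
There is $\delta_0>0$ such that the following hold for $\delta\leq\delta_0$ and every calm ball $B(q,\sigma)$.
\begin{enumerate}
\item\label{it:meet} Assume that $G$ meets $B(q,\sigma/10)$ and that $B(q,\sigma)$ has a $\delta$-splitting map to $\R^k$. Then $k\leq n$, and if $k=n$ then $q\in G$.
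\item\label{it:from} If $q\in G$ is $(\delta,\sigma)$-Euclidean of dimension $n$, then its fiber class is $\pm[T]$ and $\Theta(q,\sigma)\leq C$.
\item\label{it:to} If $q$ is $(\delta,\sigma)$-Euclidean of dimension $n$, its fiber class is $\pm[T]$, $\Theta(q,\sigma)\leq A$ and $\delta\leq\delta'(A)$, then $q\in G$.
\end{enumerate}
\end{lema}
\begin{proof}
\ref{it:meet} Take $y\in G\cap B(q,\sigma/10)$ and a corresponding chart. Interior estimates on the universal cover of the chart give $|\partial^2h|\leq C/R$ over $B^n(2R)$. As $h$ is periodic, its derivatives along the tori are $O(1/K)$ there. So on $B(y,R/2)$ the vectors $\nabla h_i$ are within $o(1)$ of the normal spaces to the tori. These spaces are Lagrangian, hence $\langle\nabla h_i,J\nabla h_j\rangle=o(1)$. By Lemma \ref{lem:regular}\ref{it:gram}, $\bar Q$ is within $C\delta+o(1)$ of the identity, and so is $Q$ at some point. Thus $2k\leq2n$. If $k=n$, Lemma \ref{lem:regular}\ref{it:smooth} applies. By the implicit function theorem, the component of the fiber of $h$ through $y$ is a graph of slope $o(1)$ over $\T$. So Lemma \ref{lem:torus} applies, with $A=C$.

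For the other two parts take $h$ as in \ref{R:split}. If Lemma \ref{lem:regular}\ref{it:smooth} applies to it, then $h$ is a proper submersion over $B^n(\sigma/4)$, hence a trivial bundle. Its fibers over $B^n(\sigma/10)$ lie in the connected subset $B(q,\sigma/8)$ of the total space. So they are connected.

\ref{it:from} By the proof of \ref{it:meet} and Lemma \ref{lem:torus}, these fibers have class $\pm[T]$ and volume at most $Ct^n$. The coarea formula and doubling give $\Theta(q,\sigma)\leq C$.

\ref{it:to} For a bump function $\chi$ on $B^n(\sigma/2)$ we have
\[
\int_{B(q,\sigma)}\chi(h)\,dh_1\wedge\dots\wedge dh_n\wedge\Omega=\pm\int_{\R^n}\chi\cdot\int_T\Omega .
\]
By \eqref{eq:period} and \eqref{eq:det}, the mean of $(\det Q)^{1/4}$ on $B(q,\sigma)$ is at least $c/A$. By the Poincar\'e inequality $\fint|Q-\bar Q|\leq\Psi(\delta)$, so $\det\bar Q\geq cA^{-4}$, and Lemma \ref{lem:regular}\ref{it:smooth} applies. By the coarea formula some fiber over $B^n(\sigma/10)$ has volume at most $CAt^n$. We conclude by Lemma \ref{lem:torus}.
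\end{proof}

\begin{prop}\label{prop:seed}
There is $W\subseteq G$ with $\mu(W)\geq c$ such that $\Theta(q,Ks)\geq c\,\Theta(q,s)$ for $q\in W$.
\end{prop}
\begin{proof}
Put $\tilde w=P_\tau w$ for a small constant $\tau$. By \eqref{eq:LY}, the operator $\nabla P_{\tau'}$ has norm at most $C/\sqrt{\tau'}$ on $L^1$. So Lemma \ref{lem:global}\ref{it:w} gives $\int|\nabla\tilde w-\nabla w|\,d\mu\leq C\sqrt\tau$. Since $w$ is bounded, we also have $|\nabla\tilde w|+|\Delta\tilde w|\leq C_\tau$, and so $\int|\nabla^2\tilde w|^2d\mu\leq C_\tau$ by the Bochner formula. Use \eqref{eq:period}, Lemma \ref{lem:global}, and the Chebyshev and weak $(1,1)$ inequalities. They allow us to fix $\tau$ and a subset $W\subseteq W_0$ of measure at least $c$, consisting of calm points $q$ at which
\[
|d\tilde w_1\wedge\dots\wedge d\tilde w_n\wedge\Omega|\geq c,\qquad\cM\big(|\nabla^2\tilde w|^2+|\nabla w|^2+t\operatorname{tr}_\omega\omega_X\big)\leq C.
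\]
Fix $q\in W$ and put $\sigma=Ks$. On $B(q,2\sigma)$, the Gram matrix of the $\nabla\tilde w_i$ and $J\nabla\tilde w_i$ is within $O(\sigma)$ of its value at $q$, in the mean. Replacing $\tilde w$ by the harmonic map with the same boundary values changes its gradient by $O(\sigma)$ in the quadratic mean. After a bounded linear transformation we get an $o(1)$-splitting map with $\det\bar Q\geq c$. Since $\vol B(q,t)\geq ct^{2n}$, Lemma \ref{lem:regular}\ref{it:smooth} shows that $B(q,\sigma/3)$ has bounded geometry at scale $t$.

The inclusion $\iota\colon(M,g)\to(X,\omega_X)$ is holomorphic, hence harmonic, with image in a fixed compact set. For $y\in B(q,\sigma/4)$ we have $t^2\fint_{B(y,t)}|d\iota|^2\leq Ct(\sigma/t)^{2n}\leq t^{1/2}$, as $a$ is small. The small energy estimate for smooth harmonic maps \cite[Theorem 2.2]{Sch} bounds $|d\iota|^2(y)$ by a constant times this mean. So $|d\iota|\leq Ct^{-3/4}$, and $\iota(B(q,\sigma/4))$ has diameter $o(1)$. Since $q\in U'$, we get $B(q,\sigma/4)\subseteq U$.

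On $U$ the map $w$ is harmonic. The mean value inequality gives $|\nabla w|\leq C$ on $B(q,\sigma/5)$, that is, $g_0\leq Cg$. The volume forms are comparable, so $g\asymp g_0$ there. In particular $\Theta(q,s)\leq C$, while $\Theta(q,Ks)\geq c$ because $q\in W_0$. Finally, $|\nabla^2w|\leq C/\sigma$ on $B(q,\sigma/6)$. So a bounded linear transform of $w$ is an $o(1)$-splitting map on $B(q,s)$, with $\det\bar Q\geq c$. Its fiber through $q$ is a torus isotopic to $T$, of diameter $O(t)$ and volume $O(t^n)$. Lemma \ref{lem:torus} gives $q\in G$.
\end{proof}

\section{The heat flow and the shape of the tori}\label{sec:heat}

Let $m(p,r)$ be the supremum of the densities of $M\setminus G$ in the balls $B(p,r')$ with $r'\geq r$. By \eqref{eq:LY}, the heat kernel measure based at $p$ satisfies
\begin{equation}\label{eq:tail}
\nu(M\setminus G)\leq Cm(p,r)\quad\text{for }\tau\geq r^2,\qquad
\int_{\{d_p\geq\Lambda\sqrt\tau\}}(1+\sqrt\tau|\nabla u|)\,d\nu\leq Ce^{-\Lambda^2/6}.
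\end{equation}
The last quantity is smaller than any power of $t$.

\subsection{Entropy in dimension \texorpdfstring{$n$}{n}}

On $G^+$ let $\Pi$ be the orthogonal projection onto the normal spaces to the tori. Extend it to $M$ as a measurable field of orthogonal projections of rank $n$. For the heat kernel based at $p$, put
\[
\cD_p(\tau)=\tau^2\int\Big|\nabla^2u-\frac{\Pi}{2\tau}\Big|^2d\nu .
\]
The next result is a collapsed version of Ni's entropy formula \cite{Ni}.

\begin{prop}\label{prop:monotone}
Fix $\eta\in(0,1)$. If $R\leq r_0\leq r_1\leq1$ and $m(p,r_0)\leq\eta$, then
\[
\bigg|\int_{r_0^2}^{r_1^2}\cD_p(\tau)\frac{d\tau}\tau-\frac12\log\frac{\Theta(p,r_0)}{\Theta(p,r_1)}\bigg|\leq C+C\sqrt\eta\,\log\frac{r_1}{r_0}.
\]
\end{prop}
\begin{proof}
Put $V(\tau)=\int\langle\nabla^2u,g-\Pi\rangle\,d\nu$. Expanding the square and using \eqref{eq:entropy}, we get
\[
\frac{\cD_p}{\tau}=-\frac{\tau I'}2-I+\frac n{4\tau}+V=-\frac12\frac d{d\tau}\Big(\tau I+\cS-\frac n2\log\tau\Big)+V .
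\]
By \eqref{eq:entropy} and \eqref{eq:dyadic}, it suffices to prove that $|V|\leq C\sqrt\eta\,(\int|\nabla^2u|^2d\nu)^{1/2}$.

Let $G'$ be the union of the tori $L\subseteq G$ which meet $B(p,\Lambda\sqrt\tau)$. By \eqref{eq:tail} we have $\nu(M\setminus G')\leq C\eta$, so the Cauchy--Schwarz inequality bounds the contribution of $M\setminus G'$. Each torus $L$ is minimal. Hence $\langle\nabla^2u,g-\Pi\rangle=\Delta_Lu$ on $L$, and this function has integral zero over $L$. For $L\subseteq G'$, the oscillation of $u$ on $L$ is at most $C\Lambda/K=o(1)$, by \eqref{eq:LY}. In a chart, $d\vol=(1+o(1))\,d\vol_L\,dx$. So the contribution of $G'$ is at most $o(1)\int|\nabla^2u|\,d\nu$.
\end{proof}

\begin{cor}\label{cor:budget}
Fix a small $\eta>0$, and assume that $R\leq r\leq1$ and $m(p,r)\leq\eta$.
\begin{enumerate}
\item\label{it:growth} At least half of $B(p,r)$ consists of points $q\in G$ with $|\log\Theta(q,r')|\leq C\sqrt\eta\,\Lambda$ for all $r'\in[R,1]$.
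\item\label{it:budget} We have $\int_{r^2}^1\cD_p\,d\tau/\tau\leq C\sqrt\eta\,\Lambda$.
\end{enumerate}
\end{cor}
\begin{proof}
By the weak $(1,1)$ inequality for radii at most $r$, and doubling for larger ones, at least half of $B(p,r)$ consists of points $q\in G$ with $m(q,R)\leq C\eta$. For such a point $\Theta(q,R)\asymp1\asymp\Theta(q,1)$. Since $\cD_q\geq0$, Proposition \ref{prop:monotone} on $[R,r']$ and on $[r',1]$ gives \ref{it:growth}. By doubling, $\log\Theta(p,r)\leq C\sqrt\eta\,\Lambda$. Now Proposition \ref{prop:monotone} at $p$ gives \ref{it:budget}.
\end{proof}

\subsection{The tori do not become thin}

We first show that $F$ concentrates near its heat averages. The argument follows Makarov's treatment of Bloch functions \cite{Mak}.

\begin{lema}\label{lem:concentration}
Fix $b>0$. For all $p\in M$ and $r\in[R,1]$, the set $\{|F-P_{r^2}F(p)|>b\Lambda\}$ has density $o(1)$ in $B(p,r)$. Moreover, $P_1F\geq\log t^{2n}-o(\Lambda)$.
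\end{lema}
\begin{proof}
Integration by parts gives
\begin{equation}\label{eq:drift}
\partial_\tau P_\tau F(p)=\int\langle\nabla F,\nabla u\rangle\,d\nu .
\end{equation}
Let $\tau\geq\tau_0:=\Lambda^2t^2$. By \eqref{eq:LY}, $u$ has bounded oscillation on balls of radius $6t$ which meet $B(p,\Lambda\sqrt\tau)$. So \eqref{eq:A} gives
\begin{equation}\label{eq:Anu}
\int_{B(p,\Lambda\sqrt\tau)}\cA\varphi\,d\nu\leq C\int\varphi\,d\nu .
\end{equation}
The complement of this ball is empty for $\tau\geq1$, and otherwise it contributes $o(1)/\tau$ to \eqref{eq:drift}, by \eqref{eq:tail}. Lemma \ref{lem:commutator} and \eqref{eq:dyadic} now give $|P_{3\tau}F-P_\tau F|\leq C$ on $M$. Applying $\nabla P_\tau$, we get $|\nabla P_{4\tau}F-\nabla P_{2\tau}F|\leq C/\sqrt\tau$. Summing over dyadic times yields
\[
|\nabla P_\tau F|^2\leq C/\tau\qquad\text{for }\tau\geq\tau_1:=2\tau_0 .
\]
Thus $\tau^{C\kappa^2}\exp(\kappa P_\tau F)$ is a supersolution of the heat equation for each $\kappa\in\R$, and
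\[
P_{r^2-\tau_1}\big(\exp(\kappa P_{\tau_1}F)\big)(p)\leq\exp\big(\kappa P_{r^2}F(p)+C\kappa^2\Lambda\big).
\]
Doubling gives $|F(x)-F(y)|\leq C\log(2+d(x,y)/t)$, so $|P_{\tau_1}F-F|\leq C\log\Lambda$. Take $\kappa=\pm cb$ and use the Chebyshev inequality and \eqref{eq:LY}. The density in question is then at most $t^{c'b^2}$. The last claim follows from the case $r=1$, because $F\geq\log t^{2n}-C$ on $W_0$.
\end{proof}

\begin{prop}\label{prop:thick}
There is $\eta_0=\eta_0(a)>0$ such that if $R\leq r\leq1$ and $m(p,r)\leq\eta_0$, then the set of points $q$ with $\vol B(q,t)<t^{2n}/K$ has density $o(1)$ in $B(p,r)$. For $r=1$ this holds without the assumption on $m$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:concentration} it suffices to prove that $|P_{r^2}F(p)-P_1F(p)|\leq a\Lambda/2$. For $q\in G$ consider, in a chart, the field $Y_q=\sum(x_j-x_j(q))\,\partial/\partial x_j$. It vanishes at $q$, and $\nabla Y_q=\Pi+o(1)$ on $B(q,2t)$. Apply Lemma \ref{lem:commutator} to $\nabla u-Y_q/(2\tau)$ if $q\in G$, and to $\nabla u$ otherwise. This gives, at every point,
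\[
|\langle\nabla F,\nabla u\rangle|\leq C\cA\Big|\nabla^2u-\frac\Pi{2\tau}\Big|+\frac{C\cdot 1_{M\setminus G}+o(1)}\tau .
\]
By \eqref{eq:tail}, \eqref{eq:drift} and \eqref{eq:Anu} we get $\tau|\partial_\tau P_\tau F(p)|\leq C\cD_p(\tau)^{1/2}+C\eta_0$ for $r^2\leq\tau\leq1$. By the Cauchy--Schwarz inequality and Corollary \ref{cor:budget}\ref{it:budget}, the total change of $P_\tau F(p)$ is at most $C\eta_0^{1/4}\Lambda$.
\end{proof}

\section{Moving the tori along geodesics}\label{sec:spread}

The aim of this section is the following result. Put
\[
Z=\{\cM\cE>K^{-N-1}\},\qquad\text{so that}\qquad\mu(Z)\leq CK^{N+1}t^2
\]
by Lemma \ref{lem:global}\ref{it:E}.

\begin{prop}\label{prop:dense}
We have $m(p,K^2s)=o(1)$, uniformly for $p\notin Z$.
\end{prop}

Its proof needs two lemmas. By \cite{Chr} there are $\lambda=\lambda(n)\in(0,1)$ and nested partitions of $M$, up to null sets, into \emph{cubes}, such that a cube of generation $j$ contains a ball of radius $c\lambda^j$ and has diameter at most $C\lambda^j$. Let $\Sigma$ be the set of powers of $\lambda$ in $[s,Ks]$.

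\begin{lema}\label{lem:euclid}
Fix $\delta>0$ and let $r\geq Ks$. The density in $B(p,2r)$ of the points which are not $(\delta,\sigma)$-Euclidean of any dimension, averaged over $\sigma\in\Sigma$, is $o(1)$.
\end{lema}
\begin{proof}
Let $e(q,\sigma)$ be the pointed Gromov--Hausdorff distance from $(M,\sigma^{-1}d,q)$ to the nearest $\R^k$, truncated at $1$. It suffices to show that its average is $o(1)$. Fix $\zeta>0$. We claim that there is $i_0=i_0(n,\zeta)$ such that each cube, of generation $j$ say, admits $i\in[1,i_0]$ for which $\sum_{l=1}^ie(\cdot,\lambda^{j+l})$ has mean at most $\zeta i$ on the cube. Otherwise, rescale a sequence of counterexamples by $\lambda^{-j}$ and pass to a measured limit. On a fixed ball of the limit, the mean of $\frac1i\sum_{l=1}^ie(\cdot,\lambda^l)$ is at least $c\zeta$ for every $i$. This contradicts \ref{R:ae} and dominated convergence.

Start from the cubes meeting $B(p,2r)$ in the generation just before $\Sigma$. Replace each cube by its descendants $i$ generations later, with $i$ as above, and repeat until $\Sigma$ is exhausted. We find that $\sum_{\sigma\in\Sigma}e(\cdot,\sigma)$ has mean at most $C\zeta(\#\Sigma+i_0)$ on $B(p,2r)$. Since $\#\Sigma\to\infty$, the lemma follows.
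\end{proof}

The next proof adapts the argument by which Colding and Naber show that a Ricci limit space has constant dimension \cite[Theorem 1.18]{CN}. Besides the dimension, we carry the fiber class along the geodesic.

\begin{lema}\label{lem:spread}
For $\kappa,\eta>0$ there is $\eta'>0$ with the following property. Let $B=B(p,r)$ with $K^2s\leq r\leq1$. Assume that the points which are not calm have density at most $\eta'$ in $B$. Assume also that $\Theta(q,Ks)\geq K^{-1/4}\Theta(q,s)$ for all $q$ in a subset of $G$ of density at least $\kappa$ in $B$. Then $M\setminus G$ has density at most $\eta$ in $B$.
\end{lema}
\begin{proof}
Fix a small $\vartheta>0$. Call $(q_0,q)\in B\times B$ \emph{extendable} if $d(q_0,q)\geq\vartheta r$ and $(q_0,q)=(\gamma(\vartheta),\gamma(1-\vartheta))$ for a minimizing geodesic $\gamma\colon[0,1]\to M$. The map $(x,y)\mapsto(\gamma_{xy}(\vartheta),\gamma_{xy}(1-\vartheta))$ is a composition of two geodesic contractions, one in each variable. By the Bishop--Gromov inequality, the image of $B\times B$ has measure at least $(1-C\vartheta)\mu(B)^2$. It lies in $B(p,(1+2\vartheta)r)^2$, which has measure at most $(1+C\vartheta)\mu(B)^2$. Thus all but a proportion $C\vartheta$ of the pairs in $B\times B$ are extendable. Let $A$ be the product of the constants in Lemma \ref{lem:criteria}\ref{it:from} and \ref{R:CN}, and fix $\delta$ small in terms of $A$.

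For a point $q$ of the given subset of $G$, the numbers
\[
\log\frac{\vol B(q,\sigma)}{\vol B(q,\lambda\sigma)}\Big/\log\frac1\lambda,\qquad\sigma\in\Sigma,
\]
are at most $2n$ and have average at least $n-\frac14-o(1)$. So a definite proportion of them are at least $n-\frac12$. By Lemma \ref{lem:euclid} we can choose $\sigma\in\Sigma$ such that this inequality holds on a subset of $G$ of density $c\kappa$ in $B$, while the points which are not $(\delta,\sigma)$-Euclidean have density $o(1)$ in $B(p,2r)$. For small $\eta'$, the calm $(\delta,\sigma)$-Euclidean points of this subset form a set $W'$ of density at least $c\kappa/2$. Their dimension is at least $n$ by \ref{R:split}, and at most $n$ by Lemma \ref{lem:criteria}\ref{it:meet}. By Lemma \ref{lem:criteria}\ref{it:from}, each $q_0\in W'$ has fiber class $\pm[T]$ and $\Theta(q_0,\sigma)\leq C$.

By the segment inequality, for all but a proportion $o(1)$ of the pairs $(q_0,q)$, the geodesic $\gamma_{q_0q}$ consists of $(\delta,\sigma)$-Euclidean points outside a set of times of measure $o(1)$. If such a pair is extendable, then \ref{R:CN}, applied with radius $\sigma/\delta=o(r)$, shows that \emph{every} point of $\gamma_{q_0q}$ is $(C\delta,\sigma)$-Euclidean. The dimension is then constant along $\gamma_{q_0q}$. If $q_0\in W'$, it equals $n$, and the fiber class is constant, too. By \ref{R:CN} we also have $\Theta(q,\sigma)\leq A$. So if $q$ is calm, then $q\in G$ by Lemma \ref{lem:criteria}\ref{it:to}.

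The points $q$ which form no such pair with a point of $W'$ have density at most $C\vartheta/\kappa$. Hence $M\setminus G$ has density at most $C\vartheta/\kappa+\eta'$ in $B$. This is at most $\eta$ for small $\vartheta$ and $\eta'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dense}]
Fix $\eta>0$, small in terms of $a$, and let $p\notin Z$. By the weak $(1,1)$ inequality and doubling, the set $\{\cM\cE>K^{-N}\}$ has density $O(1/K)$ in every ball centered at $p$. So whenever Proposition \ref{prop:thick} applies to such a ball, the points which are not calm have density $o(1)$ in it.

For $r=1$, Propositions \ref{prop:seed} and \ref{prop:thick} give the assumptions of Lemma \ref{lem:spread}. Thus $m(p,1)\leq\eta$. Assume that $m(p,2r)\leq\eta$ for some $r\in[K^2s,1]$. By doubling, $m(p,r)\leq C\eta$. Proposition \ref{prop:thick} and Corollary \ref{cor:budget}\ref{it:growth} then give the assumptions of Lemma \ref{lem:spread}, with $\kappa=\frac12$, for all balls $B(p,r')$ with $r\leq r'\leq1$. Hence $m(p,r)\leq\eta$. The smallness of $t$ required in this step does not depend on $p$ or $r$, so induction gives $m(p,K^2s)\leq\eta$.
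\end{proof}

\section{The volume of the complement}\label{sec:volume}

We estimate $\mu(M\setminus(G\cup Z))$ by the method of quantitative stratification of Cheeger and Naber \cite{ChN}. The exponent $2$ appears because $n-1$ almost parallel normal fields determine one more, by means of $\Re\Omega$.

\subsection{Cone splitting}

For $\zeta\in(0,\frac12)$, say that $y$ is \emph{$\zeta$-pinched at scale $r$} if
\[
R/\zeta\leq r\leq\zeta,\qquad m(y,\zeta r)\leq\zeta,\qquad\int_{\zeta^2r^2}^{4r^2}\cD_y(\tau)\frac{d\tau}\tau\leq\zeta .
\]

\begin{lema}\label{lem:cone}
For $\rho,\delta\in(0,1)$ there is $\zeta>0$ with the following property. Let $p\in S\subseteq B(p,r)$, and assume that all points of $S$ are $\zeta$-pinched at scale $r$. Then either $S$ is covered by $C\rho^{2-n}$ balls of radius $\rho r$ centered in $S$, or $B(p,2r)$ has a $\delta$-splitting map to $\R^n$.
\end{lema}
\begin{proof}
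Rescale so that $r=1$. In this proof, limits and $o(1)$ refer to $\zeta,t\to0$ and are uniform in $y\in S$. All $L^2$ norms are averaged over $B(p,10)$.

For $y\in S$ put $b_\tau=-2\tau\log k_\tau(y,\cdot)$, and let $\tau$ range over a fixed compact interval in $(0,4]$. By \eqref{eq:LY} and pinching, on $B(p,20)$ we have $|\nabla b_\tau|\leq C$, and $\nabla^2b_\tau-\Pi\to0$ in $L^2$ of space and time. On each torus $L\subseteq G$, the Poincar\'e inequality and minimality give
\[
\int_L|(1-\Pi)\nabla b_\tau|^2\leq C(\diam L)^2\int_L|\Delta_Lb_\tau|^2\leq o(1)\int_L|\nabla^2b_\tau|^2 .
\]
Since $M\setminus G$ has density $o(1)$, we get $(1-\Pi)\nabla b_\tau\to0$ in $L^2$. Consequently $\Delta b_\tau\to n$ and $\nabla(b_\tau-\frac12|\nabla b_\tau|^2)\to0$ in $L^2$. The heat equation reads
\[
\partial_\tau b_\tau=\Delta b_\tau+\tau^{-1}\big(b_\tau-\tfrac12|\nabla b_\tau|^2\big).
\]
So, by the Poincar\'e inequality, $b_\tau-b_{\tau'}$ is within $o(1)$ of a constant in $L^2$. By the gradient bound this holds uniformly on $B(p,10)$. By \eqref{eq:LY}, for small $\tau'$ the function $b_{\tau'}-\frac12d_y^2$ is as close to a constant as we wish. Choosing a suitable $\tau\in[1,2]$ and subtracting a constant, we obtain a function $b^y$ on $B(p,10)$ with $|\nabla b^y|\leq C$ and
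\[
\sup|b^y-\tfrac12d_y^2|+\|\nabla^2b^y-\Pi\|_2+\|(1-\Pi)\nabla b^y\|_2=o(1).
\]

For $y,y'\in S$ put $\varphi=b^y-b^{y'}$. Then $\varphi(y')-\varphi(y)=d(y,y')^2+o(1)$ and $\|\nabla^2\varphi\|_2=o(1)$. So $|\nabla\varphi|$ is within $o(1)$ of the constant $\|\nabla\varphi\|_2$ in $L^2$. The segment inequality, applied to geodesics joining small balls around $y$ and $y'$, gives $\varphi(y')-\varphi(y)\leq\|\nabla\varphi\|_2\,d(y,y')+o(1)$. Hence the bounded map $\Xi\colon S\to L^2$, $\Xi(y)=\nabla(b^y-b^p)$, satisfies
\[
\|\Xi(y)-\Xi(y')\|_2\geq d(y,y')-o(1).
\]
If $\Xi(S)$ lies within $\rho/10$ of a linear subspace of dimension $n-2$, then a $\rho$-separated subset of $S$ has at most $C\rho^{2-n}$ points. This is the first alternative.

Otherwise the Gram--Schmidt process gives linear combinations $\varphi_1,\dots,\varphi_{n-1}$ of functions $b^y-b^p$, with coefficients bounded in terms of $\rho$, whose gradients are orthonormal in $L^2$. Their Hessians tend to zero. So, up to errors which tend to zero in $L^2$, the $\nabla\varphi_i$ are pointwise orthonormal and normal to the tori. Define a bounded vector field $Y$ by
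\[
\langle Y,v\rangle=\Re\Omega(J\nabla\varphi_1,\dots,J\nabla\varphi_{n-1},Jv).
\]
Then $\|\nabla Y\|_2=o(1)$. The tori are calibrated by $\Re\Omega$, so up to the same kind of error, $Y$ completes the $\nabla\varphi_i$ to an orthonormal basis of the normal space. The function $\varphi_n=\langle\nabla b^p,Y\rangle$ satisfies $\nabla\varphi_n=\Pi Y+o(1)=Y+o(1)$ in $L^2$. Thus each $\nabla\varphi_i$ is close in $L^2$ to a field whose divergence tends to zero. The diameter of the rescaled manifold tends to infinity, so the Poincar\'e inequality for functions vanishing outside $B(p,4)$ holds with a uniform constant. Therefore replacing $\varphi_i$ on $B(p,4)$ by the harmonic function with the same boundary values changes its gradient by $o(1)$ in $L^2$. This gives the second alternative.
\end{proof}

\subsection{The covering argument}

\begin{proof}[Proof of Theorem \ref{theo:main}]
We take $X_z^{\sm}=G$. By Lemma \ref{lem:glue} it remains to prove \ref{it:volume}. We fix $\rho$ small in terms of $a$, then $\delta$ small in terms of $a$ and $\rho$, and then $\zeta$ as in Lemma \ref{lem:cone}, with $\zeta\leq\rho$ and $\sqrt\zeta\log(1/\rho)\leq1$. Put $r_j=\rho^j$, and let $j_*$ be the last index with $r_{j_*}\geq K^3s$. Note that $j_*$ is comparable to $\Lambda$.

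Let $S=M\setminus(G\cup Z)$ and $y\in S$. By Propositions \ref{prop:dense} and \ref{prop:thick}, the ball $B(y,r_{j_*}/2)$ is calm, and $G$ meets $B(y,r_{j_*}/20)$. Since $y\notin G$, Lemma \ref{lem:criteria}\ref{it:meet} shows that
\begin{equation}\label{eq:nosplit}
B(y,r_{j_*}/2)\text{ has no $\delta_0$-splitting map to }\R^n .
\end{equation}
Let $\cJ(y)$ be the set of indices $j<j_*$ such that $y$ is not $\zeta$-pinched at scale $r_j$. By Proposition \ref{prop:dense} and Corollary \ref{cor:budget}\ref{it:budget}, the integral of $\cD_y\,d\tau/\tau$ over $[K^4s^2,1]$ is $o(\Lambda)$. Hence $\#\cJ(y)=o(\Lambda)$, and there are only $e^{o(\Lambda)}=t^{-o(1)}$ possibilities for the set $\cJ(y)$. Fix one of them, $\cJ$, and put
\[
S_\cJ=\{y\in S:\cJ(y)=\cJ\},\qquad\phi_j=\sup_{p\in S_\cJ}\frac{\mu(S_\cJ\cap B(p,r_j))}{\mu(B(p,r_j))}\leq 1 .
\]
A covering by balls of radius $r_{j+1}$ with bounded overlap shows that $\phi_j\leq C\phi_{j+1}$ for every $j$.

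Let $j<j_*$, $j\notin\cJ$ and $p\in S_\cJ$. Apply Lemma \ref{lem:cone} to $S_\cJ\cap B(p,r_j)$. In the first alternative, each ball of the covering has measure at most $C\rho^n\mu(B(p,r_j))$, by Proposition \ref{prop:monotone} and pinching. So the density of $S_\cJ$ in $B(p,r_j)$ is at most $C\rho^2\phi_{j+1}$.

In the second alternative, let $h$ be the splitting map. We claim that each $y\in S_\cJ\cap B(p,r_j)$ has an index $i\in(j,j_*]$ with
\begin{equation}\label{eq:stop}
r_i^2\fint_{B(y,r_i)}|\nabla^2h|^2\geq\delta\rho^{a(i-j)}.
\end{equation}
Indeed, otherwise we sum the Poincar\'e inequality over the balls $B(y,r_i)$. This shows that the mean of $|\langle\nabla h_k,\nabla h_l\rangle-\delta_{kl}|$ on $B(y,r_{j_*})$ is at most $C_{a,\rho}\sqrt\delta\leq\delta_0^2$, contrary to \eqref{eq:nosplit}. For each $i$, cover the points satisfying \eqref{eq:stop} by balls of radius $r_i$ centered at such points, with bounded overlap. Since $r_j^2\fint_{B(p,2r_j)}|\nabla^2h|^2\leq C\delta^2$, their total measure is at most $C\delta\rho^{(2-a)(i-j)}\mu(B(p,r_j))$. Altogether,
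\[
\phi_j\leq\max\Big\{C\rho^2\phi_{j+1},\ C\delta\sum_{j<i\leq j_*}\rho^{(2-a)(i-j)}\phi_i\Big\}\qquad\text{for }j\notin\cJ .
\]
Here $C$ depends on neither $\rho$ nor $\delta$, so we may assume that $C\rho^{2a}\leq1$ and $C\delta\leq1-\rho^a$. Downward induction on $j$ gives
\[
\phi_j\leq\rho^{(2-2a)(j_*-j)}(C\rho^{-2})^{\#(\cJ\cap[j,j_*))}.
\]
For $j=0$ this reads $\mu(S_\cJ)\leq t^{-o(1)}r_{j_*}^{2-2a}$. Summing over $\cJ$ and adding $\mu(Z)$, we get
\[
\mu(M\setminus G)\leq t^{-o(1)}(K^{N_1+4}t)^{2-2a}+CK^{N+1}t^2\leq t^{2-C(n)a}.
\]
Since $a$ can be taken arbitrarily small, the theorem follows.
\end{proof}

\section{Sharpness of the exponent}\label{sec:sharp}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
The Ricci-flat metric is a product. By Lemma \ref{lem:global}\ref{it:W0}, its class is comparable to $t$ times the polarization. So $\vol S_z\asymp t^2$, and $E_z$ is a flat torus of area $\asymp t$ whose shortest closed geodesic has length $\asymp t$. In particular, balls of radius comparable to $R$ in $E_z$ have area $\asymp tR$.

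We may assume that the projection $V\subseteq S_z$ of $X_z^{\sm}$ is nonempty. The fibers have volume $\asymp t^n$, by Theorem \ref{theo:main}\ref{it:slag} and \eqref{eq:period}. So Theorem \ref{theo:main}\ref{it:flat} shows that for $q\in V$, the ball $B(q,R/2)\subseteq S_z$ has curvature $o(R^{-2})$ and volume $\asymp t^2R^2=o(R^4)$.

Suppose that every point of $S_z$ is within distance $R/4$ of $V$. Then $S_z$, rescaled by $R^{-2}$, has bounded curvature, and its injectivity radius is $o(1)$ everywhere. By Cheeger and Gromov \cite{CG}, such a manifold has Euler characteristic zero, whereas $\chi(S_z)=24$. Since $S_z$ is connected, there is therefore a point $y$ at distance exactly $R/4$ from $V$. By doubling, $\vol B(y,R/4)\geq ct^2R^2$. The set $B(y,R/4)\times E_z^{n-2}$ is disjoint from $X_z^{\sm}$, so $\mu_z(X_z\setminus X_z^{\sm})\geq cR^2$. The result follows because $R/t\to\infty$.
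\end{proof}

\begin{thebibliography}{CGT}

\bibitem[And]{And} M.~T. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. \textbf{102} (1990).

\bibitem[BL]{BL} H.~Blum and Y.~Liu, \emph{Valuative independence for Calabi--Yau varieties}, arXiv:2604.27890.

\bibitem[BJ]{BJ} S.~Boucksom and M.~Jonsson, \emph{Tropical and non-Archimedean limits of degenerating families of volume forms}, J. \'Ec. polytech. Math. \textbf{4} (2017).

\bibitem[BK]{BK} P.~Buser and H.~Karcher, \emph{Gromov's almost flat manifolds}, Ast\'erisque \textbf{81} (1981).

\bibitem[Ch]{Ch} J.~Cheeger, \emph{Degeneration of Riemannian metrics under Ricci curvature bounds}, Lezioni Fermiane, Scuola Normale Superiore, Pisa, 2001.

\bibitem[CC1]{CC1} J.~Cheeger and T.~H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. \textbf{144} (1996).

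\bibitem[CC2]{CC2} J.~Cheeger and T.~H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below.~I}, J. Differential Geom. \textbf{46} (1997).

\bibitem[CG]{CG} J.~Cheeger and M.~Gromov, \emph{Collapsing Riemannian manifolds while keeping their curvature bounded.~I, II}, J. Differential Geom. \textbf{23} (1986) and \textbf{32} (1990).

\bibitem[CGT]{CGT} J.~Cheeger, M.~Gromov and M.~Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. \textbf{17} (1982).

\bibitem[ChN]{ChN} J.~Cheeger and A.~Naber, \emph{Lower bounds on Ricci curvature and quantitative behavior of singular sets}, Invent. Math. \textbf{191} (2013).

\bibitem[CT]{CT} J.~Cheeger and G.~Tian, \emph{Curvature and injectivity radius estimates for Einstein 4-manifolds}, J. Amer. Math. Soc. \textbf{19} (2006).

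\bibitem[Chr]{Chr} M.~Christ, \emph{A $T(b)$ theorem with remarks on analytic capacity and the Cauchy integral}, Colloq. Math. \textbf{60/61} (1990).

\bibitem[Col]{Col} T.~H. Colding, \emph{Ricci curvature and volume convergence}, Ann. of Math. \textbf{145} (1997).

\bibitem[CN]{CN} T.~H. Colding and A.~Naber, \emph{Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications}, Ann. of Math. \textbf{176} (2012).

\bibitem[DL]{DL} R.~J. DiPerna and P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. \textbf{98} (1989).

\bibitem[FP]{FP} J.~Fern\'andez de Bobadilla and T.~Pe{\l}ka, \emph{Fibrations by Lagrangian tori for maximal Calabi--Yau degenerations and beyond}, arXiv:2312.13248.

\bibitem[Gr]{Gr} M.~Gromov, \emph{Almost flat manifolds}, J. Differential Geom. \textbf{13} (1978).

\bibitem[GW]{GW} M.~Gross and P.~M.~H. Wilson, \emph{Large complex structure limits of K3 surfaces}, J. Differential Geom. \textbf{55} (2000).

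\bibitem[Ham]{Ham} R.~S. Hamilton, \emph{A matrix Harnack estimate for the heat equation}, Comm. Anal. Geom. \textbf{1} (1993).

\bibitem[KW]{KW} V.~Kapovitch and B.~Wilking, \emph{Structure of fundamental groups of manifolds with Ricci curvature bounded below}, arXiv:1105.5955.

\bibitem[KS]{KS} M.~Kontsevich and Y.~Soibelman, \emph{Homological mirror symmetry and torus fibrations}, Symplectic geometry and mirror symmetry (Seoul, 2000), World Scientific, 2001.

\bibitem[LY]{LY} P.~Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. \textbf{156} (1986).

\bibitem[Li1]{Li1} Y.~Li, \emph{Strominger--Yau--Zaslow conjecture for Calabi--Yau hypersurfaces in the Fermat family}, Acta Math. \textbf{229} (2022).

\bibitem[Li2]{Li2} Y.~Li, \emph{Metric SYZ conjecture and non-Archimedean geometry}, Duke Math. J. \textbf{172} (2023).

\bibitem[Li3]{Li3} Y.~Li, \emph{Valuative independence and metric SYZ conjecture}, arXiv:2605.00516.

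\bibitem[LT]{LT} Y.~Li and V.~Tosatti, \emph{Diameter bounds for degenerating Calabi--Yau metrics}, J. Differential Geom. \textbf{127} (2024).

\bibitem[Mak]{Mak} N.~G. Makarov, \emph{On the distortion of boundary sets under conformal mappings}, Proc. London Math. Soc. \textbf{51} (1985).

\bibitem[McL]{McL} R.~C. McLean, \emph{Deformations of calibrated submanifolds}, Comm. Anal. Geom. \textbf{6} (1998).

\bibitem[Ni]{Ni} L.~Ni, \emph{The entropy formula for linear heat equation}, J. Geom. Anal. \textbf{14} (2004).

\bibitem[Sch]{Sch} R.~Schoen, \emph{Analytic aspects of the harmonic map problem}, Seminar on nonlinear partial differential equations, MSRI Publ. \textbf{2}, Springer, 1984.

\bibitem[SYZ]{SYZ} A.~Strominger, S.-T. Yau and E.~Zaslow, \emph{Mirror symmetry is $T$-duality}, Nuclear Phys. B \textbf{479} (1996).

\bibitem[Zh]{Zh} Y.~Zhang, \emph{Collapsing of Calabi--Yau manifolds and special Lagrangian submanifolds}, arXiv:0911.1028.

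\end{thebibliography}
\end{document}
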